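\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\BC}{\mathbb C}\newcommand{\BR}{\mathbb R}
\newcommand{\Fg}{\mathfrak g}\newcommand{\Fh}{\mathfrak h}\newcommand{\Fk}{\mathfrak k}
\newcommand{\Fl}{\mathfrak l}\newcommand{\Fp}{\mathfrak p}\newcommand{\Fs}{\mathfrak s}
\newcommand{\Ft}{\mathfrak t}\newcommand{\Fn}{\mathfrak n}\newcommand{\Fc}{\mathfrak c}
\newcommand{\CO}{\mathcal O}\newcommand{\CM}{\mathcal M}\newcommand{\CD}{\mathcal D}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\tr}{\mathrm{tr}}\newcommand{\EP}{\mathrm{EP}}
\newcommand{\vol}{\mathrm{vol}}\newcommand{\Res}{\mathrm{Res}}\newcommand{\Nil}{\mathrm{Nil}_{reg}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

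\begin{document}
\title[Multiplicity formula]{A Multiplicity Formula for Reductive Spherical Pairs over the Reals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a multiplicity formula for every reductive spherical subgroup $H$ of a real reductive group $G$, extending Wan's formula for $K$-types. It expresses the Euler--Poincar\'e characteristic of the restriction to $H$ of a Casselman--Wallach representation through the regular germs of its character. The support is the one conjectured by Wan. The conjectured weights are not correct in general: some weights must be negative. As part of the proof we show that algebraic and smooth homology agree for all these pairs, which gives automatic continuity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\mathbf G$ be a connected reductive group over $\BR$ and $\mathbf H$ a reductive $\BR$-subgroup, possibly disconnected. We assume that $\mathbf H$ is spherical, i.e.\ that it has an open orbit on the complex flag variety. Write $G,H$ for the real points, and choose a maximal compact subgroup $K$ of $G$ such that $L=K\cap H$ is maximal compact in $H$. For a Casselman--Wallach representation $\pi$ of $G$ and a finite dimensional representation $\omega$ of $H$, this paper computes
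$$\EP(\pi,\omega)=\sum_i(-1)^i\dim H_i^{\mathcal S}(H,\pi\otimes\omega^\vee),$$
where $H_i^{\mathcal S}$ is Schwartz homology \cite{CS}. The term $i=0$ is the multiplicity $m(\pi,\omega)=\dim\Hom_H(\pi,\omega)$. It is the only term when $H$ is compact.

Following Prasad \cite{Pr}, Wan \cite{Wan22} conjectured that $\EP(\pi,\omega)$ is an integral of regular germs of the character of $\pi$. In \cite{Wan21} he proved this for $H=K$ by a local trace formula. Archimedean formulas of this kind are known for some other pairs, such as the diagonal subgroup \cite{HMS}, the pair $(\mathrm{GL}_{n+1}\times\mathrm{GL}_n,\mathrm{GL}_n)$ \cite{WZ}, and tempered multiplicities for unitary Gan--Gross--Prasad pairs \cite{B15}. For general $H$, Kitagawa and Li proved finiteness of the homology of Harish-Chandra modules, and Li raised the question of comparing it with Schwartz homology (see \cite{Li}).

\subsection{Main results}
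For $t\in L$ let $\Fg_t,\Fh_t$ be the centralizers of $t$ in the Lie algebras. Let $\mathcal S(G,H)$ be the set of $t\in L$ such that $\Fg_t$ is quasi-split, $(\Fg_t,\Fh_t)$ is a minimal spherical pair, and the center of $\Fg_t$ meets $\Fh$ only inside $\mathrm{Lie}(L)$. This is the support proposed in \cite{Wan22}. Up to $L$-conjugacy it consists of the generic points of a finite set $\mathcal T(G,H)$ of cosets $Z$ of compact tori. Define
\begin{multline}\label{mgeom}
m_{geom}(\pi,\omega)=\sum_{Z\in\mathcal T(G,H)}\frac{1}{|N_L(Z):L_t^\circ|}\\
\times\int_Z^{*}D^H(t)\,\theta_{\omega^\vee}(t)\sum_{\CO\in\Nil(\Fg_t)}a(\Fg_t,\Fh_t,\CO)\,c_{\pi,\CO}(t)\,dt ,
\end{multline}
where
\begin{itemize}
\item $c_{\pi,\CO}(t)$ is the germ at $t$ of the character of $\pi$ attached to the regular nilpotent orbit $\CO$;
\item $D^H(t)=\det(1-t\,|\,\Fh/\Fh_t)$, and $\theta_{\omega^\vee}$ is the character of $\omega^\vee$;
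\item $N_L(Z)$ is the stabilizer of $Z$ under conjugation, and $L_t^\circ$ is the connected centralizer of a generic $t\in Z$;
\item $a(\Fg_t,\Fh_t,\CO)$ is the explicit residue \eqref{constant}, which does not depend on $\pi$ or $\omega$.
\end{itemize}
The integrand turns out to be a rational function on $Z$. The symbol $\int^*$ denotes the average of its integrals over shifted contours (Section \ref{sec:geom}), which is the ordinary integral when there are no poles.

\begin{thm}\label{main}
For all $\pi$ and $\omega$, the spaces $H_i^{\mathcal S}(H,\pi\otimes\omega^\vee)$ are finite dimensional and
$$\EP(\pi,\omega)=m_{geom}(\pi,\omega).$$
In particular $m(\pi,\omega)=m_{geom}(\pi,\omega)$ for every compact spherical subgroup $H$.
\end{thm}

For $H=K$ the integrand in \eqref{mgeom} is that of \cite[Theorem 1.1]{Wan21} (Section \ref{sec:K}). Only the regularization differs: contour shifts replace the factor $\Delta(t)^s$ used there.

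The weights proposed in \cite{Wan22} are nonnegative, since they select a set of regular nilpotent orbits. This part of the conjecture is false.

\begin{prop}\label{counter}
Let $G=\mathrm{SL}_2(\BR)^3$ and let $H=\mathrm{SL}_2(\BR)$ be the diagonal. At $t=\pm1$ the constants $a(\Fg,\Fh,\CO)$ equal $-1/4$ on two of the eight orbits and $1/4$ on the other six. No formula with the same support and nonnegative weights gives $\EP(\pi,1)$ for all irreducible tempered $\pi$, however its integral is regularized.
\end{prop}

The proof of Theorem \ref{main} rests on the following comparison theorem.

\begin{thm}\label{comparison}
Let $V$ be the Harish-Chandra module of $\pi$. For every finite dimensional $\Fh$-module $\omega$ and every $i$, the natural map
$$H_i(\Fh,V\otimes\omega^\vee)\to H_i(\Fh,\pi\otimes\omega^\vee)$$
is an isomorphism. If $\omega$ is a representation of $H$, then so is the natural map $H_i(\Fh,L;V\otimes\omega^\vee)\to H_i^{\mathcal S}(H,\pi\otimes\omega^\vee)$.
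\end{thm}

\begin{cor}\label{continuity}
Every element of $\Hom_{\Fh,L}(V,\omega)$ extends to a continuous $H$-map $\pi\to\omega$. Hence the multiplicity one theorems of Sun and Zhu \cite{SZ} for $(\mathrm{GL}_{n+1},\mathrm{GL}_n)$, $(\mathrm U_{n+1},\mathrm U_n)$ and $(\mathrm{SO}_{n+1},\mathrm{SO}_n)$ hold for all irreducible Harish-Chandra modules.
\end{cor}

Theorem \ref{comparison} is the reductive, absolutely spherical case of the comparison conjecture stated in \cite{AGKL}. Automatic continuity was known for symmetric subgroups \cite{BD88,BD92}. Januszewski \cite{Ja1,Ja2} recently obtained it for certain cohomologically induced modules of Gan--Gross--Prasad pairs. For the different case of nilradicals see \cite{HT,XY}.

The conjectures of \cite{Wan22} also cover Whittaker inductions and $p$-adic fields, and they predict that $m$ itself equals $m_{geom}$ for suitable tempered representations. We do not treat these cases.

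\subsection{Organization of the paper and remarks on the proofs}
We do not use a trace formula. The first step is Theorem \ref{comparison}. As in Hecht--Taylor \cite{HT}, it reduces to principal series, where we must compare regular functions on $K_\BC/M_\BC$ with smooth functions on $K/M$. Regular holonomicity lets us replace these by holomorphic and real analytic functions. The new point is that the squared radius of the Grauert tubes around $K/M$ has no critical point on any $\mathbf H$-orbit away from $K/M$. The proof is a convexity argument of Kempf--Ness type. A deformation of nilpotent elements similar to the one in Lemma \ref{convex} occurs in \cite{SV}.

The second step writes $\EP$ as the value at $q=1$ of an integral over $L$ of the graded character of $V$. Series of this kind also appear in \cite{Ja1}. The third step shows that the leading poles of the graded character are given by the regular germs, at every point of $K$. At the identity this is a case of the theorem of Schmid and Vilonen \cite{SV}, which we use. The last step is a residue calculation, modelled on Paradan's decomposition of partition functions \cite{Pa,DPV}.

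Section 2 contains preliminaries, and Section 3 defines the geometric multiplicity. The first two steps are in Section 4 and the third is in Section 5. Section 6 completes the proofs. The residue calculation is postponed to the Appendix.

\section{Preliminary}

\subsection{Notation}
Bold letters denote complex algebraic groups. By Mostow's theorem we may take $G\subset\mathrm{GL}_m(\BR)$ with $G$ and $H$ stable under $\vartheta(g)={}^tg^{-1}$, and $K=G^\vartheta$. Write $\Fg=\Fk\oplus\Fp$ and $\Fh=\Fl\oplus\Fp_H$ for the Cartan decompositions. We identify $\Fg_\BC$ with its dual by the trace form. The orthogonal complement $\Fh^\perp\subset\Fg_\BC$ is stable under $\vartheta$ and under the conjugate transpose $\xi\mapsto\xi^*$.

The form $-\tr(XY)$ makes $\Fk$ Euclidean. It defines the measures on subspaces of $\Fk$, the volumes $\vol(\cdot)$, and the orthogonal differences $\ominus$. Integrals over compact groups and their cosets use measures of total mass one.

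For $t\in K$, a subscript $t$ on a vector space denotes the $t$-fixed vectors. Let $G_t$ be the group of real points of the neutral component of the centralizer of $t$ in $\mathbf G$. Let $n_t$ be the number of positive roots of $\Fg_{t,\BC}$.

\subsection{Representations}
Casselman--Wallach representations have finite length. The functor $V\mapsto V^\infty$ from Harish-Chandra modules to such representations is exact \cite{BK}. By \cite[Theorem 7.7]{CS}, $H_*^{\mathcal S}(H,\pi\otimes\omega^\vee)$ is the homology of the relative Lie algebra complex $(\wedge^\bullet\Fp_H\otimes\pi\otimes\omega^\vee)^L$.

For a finitely generated graded $K$-equivariant $S(\Fp_\BC)$-module $E$, put
$$\chi_E(q,k)=\sum_d q^d\,\tr(k|E_d)=\frac{P(q,k)}{\det(1-qk\,|\,\Fp)}.$$
By the Koszul resolution, $P$ is a polynomial in $q$ whose coefficients are virtual characters of $K$. Filter $V$ by $V_d=U_d(\Fg)V_0$, where $V_0$ is a finite dimensional $K$-stable generating subspace. The module $\mathrm{gr}\,V$ is supported on the nilpotent cone of $\Fp_\BC$ \cite{Vo}. We call $\chi_V=\chi_{\mathrm{gr}V}$ the graded character.

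\subsection{Germs and equivariant multiplicities}\label{sec:germ}
Let $\Nil(\Fg_t)$ be the set of regular nilpotent $G_t$-orbits. It is empty unless $\Fg_t$ is quasi-split. Let $\hat j(\CO,\cdot)$ be the Fourier transform of the Liouville measure of $\CO$, which is homogeneous of degree $-n_t$. The germ expansion \cite[Section 4]{B15} of the character $\theta_\pi$ gives
\begin{equation}\label{germ}
\lim_{\lambda\to0^+}\lambda^{n_t}\theta_\pi(t\exp\lambda X)=\sum_{\CO\in\Nil(\Fg_t)}c_{\pi,\CO}(t)\,\hat j(\CO,X)\quad\text{in }L^1_{loc}(\Fg_t).
\end{equation}
For a principal series of a quasi-split group, all regular germs at $1$ equal $1$. The sum $\sum_\CO\hat j(\CO,\cdot)$ lives on the maximally split Cartan subalgebras, where it is a positive multiple of the Weyl determinant to the power $-1/2$ \cite[Section 3.4]{B15}.

Let $\CO^\vartheta\subset\Fp_{t,\BC}$ be the Sekiguchi partner of $\CO$, with the conventions of \cite{SV}. It has dimension $n_t$, and all nonregular nilpotent orbits in $\Fp_{t,\BC}$ have smaller dimension. For $\epsilon>0$ and $X\in\Fk_t$ put
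$$e_\CO(\epsilon,X)=\lim_{\lambda\to0^+}\lambda^{n_t}\chi_{\BC[\overline{\CO^\vartheta}]}(e^{-\lambda\epsilon},\exp\lambda X).$$
This is a homogeneous polynomial divided by $\det(\epsilon-X|\Fp_t)$, of total degree $-n_t$. More generally, let $E$ be a finitely generated graded $(K\cap G_t)$-equivariant $S(\Fp_{t,\BC})$-module with nilpotent support, and with multiplicity $m_\CO(E)$ along $\CO^\vartheta$. Then \cite[Section 6.6]{CG}
\begin{equation}\label{multidegree}
\lim_{\lambda\to0^+}\lambda^{n_t}\chi_E(e^{-\lambda\epsilon},\exp\lambda X)=\sum_\CO m_\CO(E)\,e_\CO(\epsilon,X).
\end{equation}

\subsection{Constant terms and residues}
Let $\mathfrak e$ be a Euclidean space, with Fourier transform $\hat f(\xi)=\int f(X)e^{i\langle\xi,X\rangle}dX$. Let $\alpha_1,\dots,\alpha_r\in\mathfrak e^*$, possibly zero, and put $R(\epsilon,X)=\prod_j(\epsilon-i\alpha_j(X))^{-1}$.

\begin{lem}\label{constant term}
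\begin{enumerate}
\item Let $g(\epsilon,X,z)$ be smooth, where $z$ is a parameter in a manifold. As $\epsilon\to0^+$, the distribution $gR$ has an asymptotic expansion in integral powers of $\epsilon$. Denote its constant term by $[gR]$. If $g$ vanishes to order at least $r-c$ in $(\epsilon,X)$, and $g_0$ is its Taylor part of degree $r-c$, then
$$\lim_{\lambda\to0^+}\lambda^c[gR](\lambda X,z)=[g_0R].$$
\item Let $F=g_0R$ be homogeneous of degree $-\dim\mathfrak e$, with $g_0$ a polynomial. On each chamber of a hyperplane arrangement depending only on the $\alpha_j$, the Fourier transform of $F(1,\cdot)$ agrees with an entire function. For $\xi$ in the chamber, let $\Res_\xi F$ be the value of this function at $0$. Then the Fourier transform of $[F]$ equals the constant $\Res_\xi F$ on the chamber.
\end{enumerate}
\end{lem}

\begin{proof}
Apply partial fractions to the linear forms $\epsilon$ and $\epsilon-i\alpha_j$. This writes $R$ as a combination of terms $\epsilon^{-b}\prod_{j\in J}(\epsilon-i\alpha_j)^{-b_j}$ of degree $-r$, with $(\alpha_j)_{j\in J}$ linearly independent. Moreover
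\begin{equation}\label{laplace}
(\epsilon-ix)^{-b}=\frac1{(b-1)!}\int_0^\infty s^{b-1}e^{-s\epsilon}e^{isx}\,ds
\end{equation}
is a smooth family of tempered distributions for $\epsilon\geq0$. Hence $R\sim\sum_k\epsilon^ku_k$, with $k$ bounded below and $u_k$ homogeneous of degree $-r-k$. Thus
$$[gR]=\sum_{k\ge0}\frac1{k!}\,\partial_\epsilon^kg(0,X,z)\,u_{-k}(X).$$
The $k$-th coefficient vanishes to order $r-c-k$ in $X$, and (1) follows.

For (2), consider a term of the decomposition multiplied by $g_0$. If its $\alpha_j$ do not span $\mathfrak e^*$, its Fourier transform is supported on a proper subspace. If they do, then by \eqref{laplace} it is a sum of derivatives of exponential polynomials cut off to a simplicial cone. This proves the first assertion. By homogeneity $\hat F(\epsilon,\xi)=\hat F(1,\epsilon\xi)$, which proves the second.
\end{proof}

We write $\int_{\mathfrak e}^*F$ for the average of $\Res_\xi F$ over the unit sphere; for $\mathfrak e=0$ it is $F(1)$. It is a finite sum over chambers, weighted by solid angles. It equals $\int F(1,X)dX$ whenever that integral converges absolutely.

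\subsection{Spherical pairs}
The group $\mathbf H^\circ$ has finitely many orbits on the flag variety $\mathcal B$ \cite{Br}. The next lemma is known (cf.\ \cite{Kn}); we include a short proof.

\begin{lem}\label{nullcone}
If $\xi\in\Fh^\perp$ is nilpotent, there is a Hermitian $Y\in\Fh_\BC$ such that $\xi$ lies in the sum of the positive eigenspaces of $\mathrm{ad}\,Y$.
\end{lem}

\begin{proof}
Let $\mu:T^*\mathcal B\to\Fg_\BC$ be the moment map; its image is the nilpotent cone. The variety $\mu^{-1}(\Fh^\perp)$ is the union of the conormal bundles of the orbits, so it is conic and Lagrangian.

Let $f$ be a homogeneous $\mathbf H^\circ$-invariant polynomial on $\Fg_\BC$ of positive degree. The Hamiltonian flow of $f\circ\mu$ preserves $\mu^{-1}(\Fh^\perp)$. So $f\circ\mu$ is constant on each irreducible component of this Lagrangian, and by homogeneity it vanishes there. Thus $f(\xi)=0$.

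By the Hilbert--Mumford criterion, a cocharacter of $\mathbf H^\circ$ contracts $\xi$ to $0$. After conjugating it within its own parabolic subgroup, we may assume that its differential $Y$ is Hermitian.
\end{proof}

For $t\in L$, let $T_t\subset L$ be the torus whose Lie algebra $\Ft$ is the intersection of $\Fl$ with the center of $\Fg_t$.

\begin{lem}\label{dimension}
For $t\in L$, the pair $(\Fg_t,\Fh_t)$ is spherical and $\dim\Fh_t-\dim\Ft\geq n_t$.
\end{lem}

\begin{proof}
The flag variety $\mathcal B_t$ of $\Fg_{t,\BC}$ is a component of the fixed locus $\mathcal B^t$. Some $\mathbf H^\circ$-orbit contains an open subset of $\mathcal B_t$. At a point $x$ of this subset, $T_x\mathcal B_t\subset(\Fh_\BC\cdot x)_t=\Fh_{t,\BC}\cdot x$. Finally, the center of $\Fg_t$ acts trivially on $\mathcal B_t$.
\end{proof}

\section{The geometric multiplicity}\label{sec:geom}

\begin{defn}
Let $\mathcal S(G,H)$ be the set of $t\in L$ such that $\Fg_t$ is quasi-split and $\dim\Fh_t-\dim\Ft=n_t$. Let $\mathcal T(G,H)$ be a set of representatives for the $L$-conjugacy classes of the cosets $Z=tT_t$ with $t\in\mathcal S(G,H)$. A point $t'\in Z$ is \emph{generic} if $\Fg_{t'}=\Fg_t$.
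\end{defn}

By the proof of Lemma \ref{dimension}, the equality of dimensions means two things: $(\Fg_t,\Fh_t)$ is minimal in the sense of \cite{Wan22}, and $\Ft$ is the whole intersection of $\Fh$ with the center of $\Fg_t$. So the definition agrees with the one in the introduction. The finiteness of $\mathcal T(G,H)$ will be seen in Section \ref{sec:proof}.

\begin{defn}
Let $t\in\mathcal S(G,H)$, and let $S$ be a maximal torus of $L_t^\circ$, with Weyl group $W_t$. Put
$$F_\CO(\epsilon,X)=e_\CO(\epsilon,X)\det(\epsilon-X\,|\,\Fp_{H,t})\det(X\,|\,\Fl_t/\Fs),\qquad X\in\Fs\ominus\Ft.$$
This function is homogeneous of degree $-\dim(\Fs\ominus\Ft)$. Define
\begin{equation}\label{constant}
a(\Fg_t,\Fh_t,\CO)=\frac1{|W_t|\,\vol(S/T_t)}\int^*_{\Fs\ominus\Ft}F_\CO .
\end{equation}
\end{defn}

\begin{defn}
Let $f$ be a rational function on $Z=tT_t$ whose poles lie on the hypersurfaces where an eigenvalue of the adjoint action on $\Fg_\BC$ becomes $1$. Then $\int_Z^*f$ is the average, over the unit sphere of $\Ft$, of the integrals
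$$\int_Zf(z\exp(i\xi))\,dz.$$
For $\Ft=0$ it is $f(t)$.
\end{defn}

If $\xi$ is not annihilated by any nonzero weight of $\Ft$ on $\Fg_\BC$, the shifted contour misses the poles, and the integral depends only on the chamber of $\xi$. This completes the definition of \eqref{mgeom}.

\begin{rmk}
Let $A_{G,H}$ be the identity component of the real points of the largest split torus in the center of $\mathbf G$ that lies in $\mathbf H$. If $A_{G,H}\neq1$, then $\mathcal S(G,H)$ is empty and the theorem says $\EP=0$. In that case $H=H^1\times A_{G,H}$, where $H^1$ is the common kernel of the squares of suitable rational characters of $\mathbf G$. The subgroup $H^1$ is again spherical, and Theorem \ref{main} for $H^1$ is the formula with fixed central character.
\end{rmk}

\section{The homological side}

\subsection{A convexity lemma}

\begin{lem}\label{convex}
Let $\eta\in\Fg_\BC$ be nilpotent and let $U=(\eta+\eta^*)/2$. If both $U$ and $\xi=e^U\eta e^{-U}$ lie in $\Fh^\perp$, then $U=0$.
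\end{lem}

\begin{proof}
Choose $Y$ for $\xi$ as in Lemma \ref{nullcone}. Let $W_j\subset\BC^m$ be the sum of the eigenspaces for the $j$ largest eigenvalues of $Y$, so that $\xi W_j\subset W_{j-1}$. Write $P_W$ for the orthogonal projection onto a subspace $W$. Then $Y=b_0+\sum_jb_jP_{W_j}$, where the sum is over the proper nonzero $W_j$ and every $b_j$ in it is positive.

Let $w_j$ span the top exterior power of $W_j$, and put
$$f_j(s)=\tr(P_{e^{sU}W_j}U)=\frac d{ds}\log\|e^{sU}w_j\|.$$
The function $\log\|e^{sU}w_j\|$ is strictly convex unless $w_j$ is an eigenvector of $U$. So $f_j$ is strictly increasing, unless $UW_j\subset W_j$, in which case it is constant.

The nilpotent matrix $\eta$ preserves $e^{-U}W_j$, so $\tr(P_{e^{-U}W_j}\eta)=0$. Taking real parts gives $f_j(-1)=0$, and hence $f_j(0)\geq0$. Since $\tr\,U=0$ and $U\in\Fh^\perp$,
$$0=\tr(YU)=\sum_jb_jf_j(0).$$
Thus $f_j(0)=f_j(-1)$ for all $j$, and $U$ preserves every $W_j$. Being Hermitian, $U$ is block diagonal. It follows that $\eta=e^{-U}\xi e^U$ is strictly block upper triangular. Its Hermitian part $U$ then has zero diagonal blocks, so $U=0$.
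\end{proof}

\subsection{Principal series}
Let $Q=MAN$ be a minimal parabolic subgroup with $M\subset K$. For $\nu\in\mathfrak a_\BC^*$, let $I(\nu)$ be the space of smooth functions on $G$ with $f(gman)=a^{-\nu}f(g)$.

The open $\mathbf K$-orbit $\Omega=\mathbf K/\mathbf M$ in $\mathbf G/\mathbf Q$ is an affine complexification of $K/M$. Restriction to $K$ identifies $I(\nu)$ with $C^\infty(K/M)$, and its $K$-finite vectors with $\BC[\Omega]$.

The map $a:kq\mapsto q\mathbf M\mathbf N$ is a morphism from $\mathbf K\mathbf Q$ to the torus $\mathbf Q/\mathbf M\mathbf N$. So the multivalued function $a^\nu$ defines a regular connection of rank one on $\mathbf K\mathbf Q$. An element of $\Fg$ acts on $I(\nu)$ by its left translation vector field conjugated by $a^\nu$. This is an algebraic first order operator on $\Omega$.

For a finite dimensional $\Fh$-module $\omega$, put
$$\CM=\CD_\Omega\otimes^{\mathbb L}_{U(\Fh_\BC)}\omega,$$
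represented by the finite free complex $\CD_\Omega\otimes\wedge^\bullet\Fh\otimes\omega$. For a $\CD_\Omega$-module $\mathcal F$, the complex $\Hom_\CD(\CM,\mathcal F)$ is the $\Fh$-cochain complex of $\mathcal F\otimes\omega^\vee$. Since $\Fh$ is unimodular, it is also the chain complex, up to a shift. We identify $T_y^*\Omega$ with the nilradical $\Fn_y$ of the stabilizer of $y$ in $\Fg_\BC$.

\begin{lem}\label{regular}
The cohomology of $\CM$ is regular holonomic. Its characteristic variety lies in $\Lambda=\{(y,\xi):\xi\in\Fn_y\cap\Fh^\perp\}$.
\end{lem}

\begin{proof}
The symbol complex of $\CM$ is a Koszul complex, exact outside $\Lambda$. This gives the second assertion.

For the first we may take $\omega$ irreducible. Regular holonomicity can be checked after the smooth surjection $\mathbf K\mathbf Q\to\Omega$, and after tensoring with a regular connection of rank one. Twisted by $a^\nu$, the pull-back of $\CM$ is the restriction to $\mathbf K\mathbf Q$ of $\CD_{\mathbf G}\otimes^{\mathbb L}_{U(\mathfrak r)}\rho$. Here $\mathfrak r=\Fh_\BC\oplus\mathfrak q_\BC$ acts by left and right translation, and $\rho$ is the tensor product of $\omega$ with the character $-\nu$ of $\mathfrak q$.

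Write $\rho=\rho_0\otimes\kappa$, where $\rho_0$ is an algebraic representation of a finite cover $\mathbf R$ of $\mathbf H^\circ\times\mathbf Q$, and $\kappa$ is a character of $\mathfrak r$ coming from a torus quotient of $\mathbf R$. By Cartan's homotopy formula, the cohomology modules of $\CD_{\mathbf G}\otimes^{\mathbb L}_{U(\mathfrak r)}\rho$ are coherent and $\mathbf R$-equivariant with twist $\kappa$.

The group $\mathbf R$ has finitely many orbits on $\mathbf G$, so the argument of \cite[Theorem 11.6.1]{HTT} applies. The modules are holonomic, and each simple subquotient is the minimal extension of a connection on an orbit. The pull-back of that connection to $\mathbf R$ is a sum of copies of the rank one connection defined by $\kappa$. This comes from an invariant connection on a torus, so it is regular.
\end{proof}

\begin{prop}\label{principal}
The inclusion $\BC[\Omega]\subset C^\infty(K/M)$ induces an isomorphism on $H_*(\Fh,\,\cdot\otimes\omega^\vee)$.
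\end{prop}

\begin{proof}
We use three standard theorems.
\begin{enumerate}
\item[(a)] For a regular holonomic complex on a smooth variety, the algebraic and holomorphic solution complexes have the same global hypercohomology \cite[Chapter 7]{HTT}.
\item[(b)] For a regular holonomic complex on the complexification of a real analytic manifold, the complexes of real analytic and of $C^\infty$ solutions are quasi-isomorphic \cite{Ka}, \cite[Section 6]{KS96}.
\item[(c)] The microsupport of the holomorphic solution complex $\mathcal G$ lies in the characteristic variety \cite[Theorem 11.3.3]{KS90}. If $\phi\ge0$ is smooth and proper, and $d\phi$ avoids the microsupport wherever $\phi>0$, then $R\Gamma(\Omega,\mathcal G)\to R\Gamma(\{\phi<b\},\mathcal G)$ is an isomorphism for every $b>0$ \cite[Corollary 5.4.19]{KS90}.
\end{enumerate}
By Lemma \ref{regular}, (a) and (b), it suffices to show that $R\Gamma(\Omega,\mathcal G)\to R\Gamma(K/M,\mathcal G)$ is an isomorphism. Letting $b\to0$ in (c), it is enough to find $\phi$ with zero set $K/M$ such that $d\phi\notin\Lambda$ elsewhere.

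By Mostow's decomposition, each $y\in\Omega$ is uniquely of the form $e^{iX}y_0$, with $y_0\in K/M$ and $X\in\Fk$ orthogonal to the stabilizer of $y_0$. Put $\phi(y)=|X|^2/2$. This function is smooth and proper.

For $y=k\mathbf M$, the number $|X|$ is the distance in the symmetric space $\mathbf K/K$ from the base point $o$ to $k\mathbf Mo$. With $U=iX$, the first variation formula gives
$$d\phi(Z\cdot y)=\mathrm{Re}\,\tr(UZ),\qquad Z\in\Fk_\BC .$$
So the element $\xi\in\Fn_y$ representing $d\phi_y$ has $\Fk_\BC$-component $U$. The element $\eta=e^{-U}\xi e^U$ of $\Fn_{y_0}$ has the same $\Fk_\BC$-component.

Since $\Fn_{y_0}$ is defined over $\BR$, the real part of $\eta$ is a nilpotent element of $\Fp$, hence zero. Thus $\eta\in U+i\Fp$, and $U$ is the Hermitian part of $\eta$.

Suppose that $\xi\in\Fh^\perp$. Then $U\in\Fh^\perp$, because $\Fh^\perp$ is $\vartheta$-stable. Lemma \ref{convex} gives $U=0$, that is, $y\in K/M$.
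\end{proof}

\subsection{The proof of the comparison theorem}
First, every irreducible $V$ embeds in $I(\nu)\otimes F$ for some $\nu$ and some algebraic representation $F$ of $\mathbf G$. Indeed, by Casselman's theorem $V$ embeds in the module induced from an irreducible representation $\sigma$ of $MA$. The restriction $\sigma|_M$ occurs in an irreducible algebraic representation of the Levi factor of $\mathbf Q$. Twisting by a high even power of $\det(\mathrm{Ad}|\Fn)$, which is trivial on $M$, makes this representation of the form $F^{\mathbf N}$. So $\sigma$ embeds in a twist of $F|_Q$ by a character of $A$, as required.

Put $C_i(V)=H_i(\Fh,(V^\infty/V)\otimes\omega^\vee)$. Proposition \ref{principal}, applied to $\omega\otimes F^\vee$, shows that all $C_i$ vanish on the Harish-Chandra module $J$ of $I(\nu)\otimes F$. Also $C_i=0$ for $i>\dim\Fh$.

Suppose that $C_{i+1}$ vanishes identically. For irreducible $V\subset J$, the exact sequence
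$$C_{i+1}(J/V)\to C_i(V)\to C_i(J)$$
gives $C_i(V)=0$. By induction on the length, $C_i$ vanishes identically. Descending induction on $i$ proves the first part of Theorem \ref{comparison}.

Now let $\omega$ be a representation of $H$, and let $\pi_L$ be the space of $L$-finite vectors in $\pi$. On the $\Fh$-chain complexes of $\pi_L\otimes\omega^\vee$ and $\pi\otimes\omega^\vee$, averaging over $L^\circ$ is homotopic to the identity, by Cartan's formula. The $L^\circ$-invariant subcomplexes coincide. Hence the $(\Fh,L)$-module $E=(\pi_L/V)\otimes\omega^\vee$ satisfies $H_*(\Fh,E)=0$.

Consider the Hochschild--Serre spectral sequence
$$H_p(\Fh,\Fl;E)\otimes H_q(\Fl)\Rightarrow H_{p+q}(\Fh,E).$$
A nonzero $H_p(\Fh,\Fl;E)$ with $p$ minimal would survive in the row $q=0$. So all these groups vanish, and therefore $H_*(\Fh,L;E)=0$. This proves Theorem \ref{comparison}. \qed

\subsection{The Euler--Poincar\'e characteristic}

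\begin{prop}\label{molien}
The spaces $H_i(\Fh,L;V\otimes\omega^\vee)$ are finite dimensional. The integral
$$\int_L\chi_V(q,k)\det(1-qk\,|\,\Fp_H)\,\theta_{\omega^\vee}(k)\,dk\qquad(|q|<1)$$
is a polynomial in $q$, and its value at $q=1$ is $\EP(\pi,\omega)$.
\end{prop}

\begin{proof}
Filter the relative complex by the finite dimensional subcomplexes with terms $(\wedge^i\Fp_H\otimes V_{d-i}\otimes\omega^\vee)^L$. The associated graded complex has homology $(E_i\otimes\omega^\vee)^L$, where $E_i=\mathrm{Tor}_i^{S(\Fp_{H,\BC})}(\mathrm{gr}V,\BC)$. The integral is the generating series of the Euler characteristics of its graded pieces. By the spectral sequence of the filtration and Theorem \ref{comparison}, it suffices to show that $(E_i\otimes\omega^\vee)^L$ is finite dimensional.

This space is a finitely generated $S(\Fp_\BC)^L$-module, and $E_i$ is supported on the set $\mathcal N'$ of nilpotent elements of $\Fp_\BC\cap\Fh^\perp$. So we must show that the homogeneous invariants of positive degree vanish on $\mathcal N'$.

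If they do not, the closure of some $\mathbf L$-orbit in $\mathcal N'$ avoids $0$. Let $\xi\ne0$ be a vector of minimal norm in this closure. Then $[\xi,\xi^*]$ is orthogonal to $\Fl$. It lies in $\Fk_\BC$, so it is orthogonal to $\Fh$. But with $Y$ as in Lemma \ref{nullcone},
$$\tr(Y[\xi,\xi^*])=\tr([Y,\xi]\xi^*)>0,$$
a contradiction.
\end{proof}

By Theorem \ref{comparison}, the Schwartz homology is now known to be finite dimensional. It is therefore Hausdorff \cite{CS}, and dualizing in degree zero gives the first assertion of Corollary \ref{continuity}. For the second, apply it to the diagonal subgroup $H'\subset G'\times H'$, where $(G',H')$ is one of the listed pairs.

\section{The distribution on the Lie algebra}

\begin{prop}\label{leading}
For $t\in K$, $X\in\Fk_t$ and $\epsilon>0$,
$$\lim_{\lambda\to0^+}\lambda^{n_t}\chi_V(e^{-\lambda\epsilon},t\exp\lambda X)=\sum_{\CO\in\Nil(\Fg_t)}c_{\pi,\CO}(t)\,e_\CO(\epsilon,X).$$
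\end{prop}

We will restrict invariant eigendistributions to submanifolds. The wave front set of $\theta_\pi$ at $g$ consists of nilpotent elements fixed by $g$, and $\Fp$ contains no nonzero nilpotent element. So $\theta_\pi$ can be restricted to $K$ and, near $t$, to $t\exp\Fg_t$ and $t\exp\Fk_t$. These restrictions are compatible with each other. The restriction to $K$ is the $K$-character $\Theta_K=\sum_\tau m(\pi,\tau)\theta_\tau$ \cite{DHV}. In the same way the distributions $\hat j(\CO,\cdot)$ restrict to $\Fk_t$.

\begin{lem}\label{independent}
The distributions $\hat j(\CO,\cdot)|_{\Fk_t}$, $\CO\in\Nil(\Fg_t)$, are linearly independent.
\end{lem}

\begin{proof}
Let $u$ be a nontrivial combination of the $\hat j(\CO,\cdot)$. It is a nonzero locally integrable function. Choose a $\vartheta$-stable Cartan subalgebra $\Fc$ on which $u\neq0$, with $\dim(\Fc\cap\Fk)$ maximal, and let $\Pi$ be the product of the positive roots.

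By Harish-Chandra's theorems \cite[Part I]{Va}, $\Pi u|_\Fc$ is locally polynomial and extends analytically to the complement of the hyperplanes of the real roots. It is homogeneous of degree zero, so it is constant on each component of this complement. The reflections in the real roots permute the components transitively.

Choose $X_0\in\Fc\cap\Fk$ annihilated only by the real roots, and let $\Fg'$ be its centralizer in $\Fg_t$. Then $\Fg'$ is split modulo its center, with maximally split Cartan subalgebra $\Fc$. By maximality, $u$ vanishes on the Cartan subalgebras of $\Fg'$ not conjugate to $\Fc$. By Section \ref{sec:germ}, we have near $X_0$ in $\Fg'$
$$u=b\,|\det(\mathrm{ad}(\cdot)\,|\,\Fg_t/\Fg')|^{-1/2}\,u',\qquad u'=\sum_{\CO'\in\Nil(\Fg')}\hat j(\CO',\cdot),$$
with a constant $b\neq0$.

The restriction of $u'$ to $\Fk\cap\Fg'$ is the Fourier transform of the image of a positive measure under a proper projection, so it is nonzero. It is homogeneous and invariant under translation by $X_0$. Hence it is nonzero in every neighborhood of $X_0$, and $u|_{\Fk_t}\neq0$.
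\end{proof}

\begin{proof}[Proof of Proposition \ref{leading}]
\emph{Step 1: the shape of the limit.} Let $\Fp'=\Fp\cap\Fp_t^\perp$. The modules $\mathrm{Tor}_i^{S(\Fp'_\BC)}(\mathrm{gr}V,\BC)$ are finitely generated over $S(\Fp_{t,\BC})$ and have nilpotent support. The element $t$ acts on them $S(\Fp_{t,\BC})$-linearly, with finitely many eigenvalues. Splitting them into eigenspaces $E_j$, the Koszul complex gives
$$\chi_V(q,t\exp X)=\det(1-qt\exp X\,|\,\Fp')^{-1}\sum_jz_j\,\chi_{E_j}(q,\exp X),$$
where $z_j$ is an eigenvalue of $t$ up to sign. The first factor is regular at $q=1$, $X=0$. By \eqref{multidegree}, the limit exists and equals $\sum_\CO m_\CO e_\CO$ for some $m_\CO\in\BC$. It remains to show that $m_\CO=c_{\pi,\CO}(t)$.

\emph{Step 2: two computations of one limit.} The $K$-multiplicities of $V$ grow polynomially, so $\chi_V(q,\cdot)\to\Theta_K$ as distributions when $q\to1^-$. By invariance the same holds on the slice $t\exp\Fk_t$ near $t$. Use Weyl's integration formula to pass to a Cartan subalgebra of $\Fk_t$, and apply Lemma \ref{constant term}(1). We obtain
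\begin{equation}\label{first}
\lim_{\lambda\to0^+}\lambda^{n_t}\Theta_K(t\exp\lambda X)=\sum_\CO m_\CO[e_\CO],
\end{equation}
where the invariant distribution $[e_\CO]$ on $\Fk_t$ is the constant term of $e_\CO(\epsilon,\cdot)$.

We claim that also
\begin{equation}\label{second}
\lim_{\lambda\to0^+}\lambda^{n_t}\Theta_K(t\exp\lambda X)=\sum_\CO c_{\pi,\CO}(t)\,\hat j(\CO,\cdot)|_{\Fk_t}.
\end{equation}
For this we may assume $\pi$ irreducible. By Harish-Chandra's descent \cite{Va}, there is an invariant analytic function $h$ near $0\in\Fg_t$, with $h(0)=1$, such that $v=h\cdot\theta_\pi(t\exp\cdot)$ is an eigendistribution of the Casimir operator $\Delta_\Fp-\Delta_\Fk$ of $\Fg_t$. Here $\Delta_\Fp$ and $\Delta_\Fk$ are the Euclidean Laplacians of $\Fp_t$ and $\Fk_t$. So $v_\lambda=\lambda^{n_t}v(\lambda\,\cdot)$ satisfies
$$\Delta_\Fp v_\lambda=(\Delta_\Fk+b\lambda^2)v_\lambda$$
for some constant $b$.

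For $\varphi\in C_c^\infty(\Fk_t)$ and $Y\in\Fp_t$, put $w_\lambda(Y)=\int v_\lambda(X+Y)\varphi(X)dX$. By the equation and \eqref{germ}, $\Delta_\Fp^kw_\lambda$ converges in $L^1_{loc}$ for every $k$. By elliptic regularity, $w_\lambda$ converges in $C^\infty$. Evaluating at $Y=0$ gives \eqref{second}.

\emph{Step 3: comparison.} Fix $\CO$. An element of $\CO^\vartheta$ lies in a unique Borel subalgebra of $\Fg_{t,\BC}$, which is $\vartheta$-stable. Cohomological induction from it, with a sufficiently dominant parameter, gives a representation of $G_t$ with associated variety $\overline{\CO^\vartheta}$.

Apply \eqref{first} and \eqref{second} to this representation at the identity. In this case the numbers $m_{\CO'}$ are the coefficients of the associated cycle, and the germs are the coefficients of the wave front cycle. These two cycles agree under the Sekiguchi correspondence \cite[Theorem 1.4]{SV}. Therefore $[e_\CO]=\hat j(\CO,\cdot)|_{\Fk_t}$.

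Returning to $\pi$, we get $\sum_\CO(m_\CO-c_{\pi,\CO}(t))\,\hat j(\CO,\cdot)|_{\Fk_t}=0$. Lemma \ref{independent} finishes the proof.
\end{proof}

\section{The geometric expansion}

\subsection{A residue formula}\label{sec:residue}
Let $S$ be a compact torus with Euclidean Lie algebra $\Fs$, and let $C$ be a principal homogeneous space under $S$. Let $\chi_j:C\to\mathrm U(1)$ be finitely many functions with $\chi_j(c\exp X)=\chi_j(c)e^{i\alpha_j(X)}$.

A \emph{flat} is a connected component of an intersection of some of the sets $\{\chi_j=1\}$; we include $C$ itself. A flat $Z$ is a coset of a subtorus $T_Z$, with Lie algebra $\Ft_Z$ and codimension $c_Z$. Let $Z'$ be the set of points of $Z$ lying in no smaller flat. We define $\int^*_Z$ as in Section \ref{sec:geom}, using the $\chi_j$ in place of the eigenvalues. Consider
$$F(q,c)=\frac{P(q,c)}{\prod_j(1-q\chi_j(c))},$$
where $P$ is a polynomial in $q$ whose coefficients are trigonometric polynomials on $C$.

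\begin{prop}\label{residue}
Suppose that for every flat $Z$ and every $z\in Z'$ the limit
$$F_z(\epsilon,X)=\lim_{\lambda\to0^+}\lambda^{c_Z}F(e^{-\lambda\epsilon},z\exp\lambda X),\qquad \epsilon>0,\ X\in\Fs\ominus\Ft_Z,$$
exists. Then $\rho_Z(z)=\int^*_{\Fs\ominus\Ft_Z}F_z$ is a rational function on $Z$, whose denominator is a product of factors $1-\chi_j$. The constant term of $\int_CF(e^{-\epsilon},c)\,dc$ as $\epsilon\to0^+$ is
$$\sum_Z\frac1{\vol(S/T_Z)}\int_Z^*\rho_Z(z)\,dz .$$
\end{prop}

The proof is given in the Appendix.

\subsection{The proof of the multiplicity formula}\label{sec:proof}
A \emph{Cartan coset} of $L$ is a set $C=kS$, where $k\in L$ and $S$ is a maximal torus of $L_k^\circ$. The torus $S$ is then maximal in $L_t^\circ$ for every $t\in C$. There are finitely many Cartan cosets up to conjugacy. For a class function $f$, Weyl's integration formula reads
$$\int_Lf(k)\,dk=\sum_{C/\text{conj}}\frac1{|N_L(C):S|}\int_Cf(c)\det(1-c\,|\,\Fl/\Fs)\,dc .$$

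We apply it to the integral in Proposition \ref{molien}. On $C$ we obtain
$$F(q,c)=\chi_V(q,c)\det(1-qc\,|\,\Fp_H)\,\theta_{\omega^\vee}(c)\det(1-c\,|\,\Fl/\Fs).$$
This has the form considered in Section \ref{sec:residue}, with the $\chi_j$ the eigenvalues of $c$ on $\Fg_\BC$. The flat $Z$ with $t\in Z'$ is $tT_t$, and $Z'$ is its set of generic points. In particular $\mathcal T(G,H)$ is finite.

Evaluate $F$ at $(e^{-\lambda\epsilon},t\exp\lambda X)$. By Proposition \ref{leading}, the first factor is $O(\lambda^{-n_t})$. The two determinants vanish to orders $\dim\Fp_{H,t}$ and $\dim\Fl_t-\dim\Fs$. Since $c_Z=\dim\Fs-\dim\Ft$,
$$\lambda^{c_Z}F=O(\lambda^{\dim\Fh_t-\dim\Ft-n_t}).$$
By Lemma \ref{dimension} the exponent is nonnegative, so the hypothesis of Proposition \ref{residue} holds. By Proposition \ref{leading}, $F_t=0$ unless $t\in\mathcal S(G,H)$, and in that case
$$F_t=D^H(t)\,\theta_{\omega^\vee}(t)\sum_\CO c_{\pi,\CO}(t)\,F_\CO .$$
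So $\rho_Z/\vol(S/T_t)$ is $|W_t|$ times the integrand of \eqref{mgeom}. In particular that integrand is rational.

It remains to collect terms. Propositions \ref{molien} and \ref{residue} express $\EP(\pi,\omega)$ as a sum over the $L$-conjugacy classes of pairs $Z\subset C$, with weights $|N_L(C)\cap N_L(Z):S|^{-1}$. Fix $Z$ and a generic $t\in Z$. The Cartan cosets containing $Z$ are the sets $tS$ with $S$ a maximal torus of $L_t^\circ$. They are permuted transitively by $L_t^\circ\subset N_L(Z)$. So each class of $Z$ occurs once, and
$$|N_L(C)\cap N_L(Z):S|=|N_L(Z):L_t^\circ|\cdot|W_t|.$$
The factors $|W_t|$ cancel, and the sum is \eqref{mgeom}. This proves Theorem \ref{main}. \qed

\subsection{The case of $K$-types}\label{sec:K}
Let $H=K$. Then $t\in\mathcal S(G,K)$ if and only if $G_t$ is split modulo its center. Let $B_t$ be a Borel subgroup of $G_t$, and let $b$ be the number of components of $B_t\cap K$. This is the constant $c(G_t,K\cap G_t,\BR)$ of \cite{Wan21}.

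A maximal compact subgroup of the real points of the adjoint group of $G_t$ preserves $\Fk_t$ and permutes $\Nil(\Fg_t)$ transitively. So the constants \eqref{constant} do not depend on $\CO$.

To find their sum, apply \eqref{first} to a spherical principal series of $G_t$. On class functions, its $(K\cap G_t)$-character is integration over $B_t\cap K$. Near $1$ this is $b^{-1}$ times integration over $T_t$. By Weyl's integration formula,
$$\frac{1}{|W_t|\,\vol(S/T_t)}\sum_\CO[F_\CO]=\frac{|K\cap G_t:K_t^\circ|}{b}\,\delta_0\quad\text{on }\Fs\ominus\Ft .$$
By Lemma \ref{constant term}(2), $\sum_\CO a(\Fg_t,\Fk_t,\CO)=|K\cap G_t:K_t^\circ|/b$.

Write $c_\pi(t)$ for the average of the regular germs. The term of \eqref{mgeom} attached to $Z$ becomes
$$\frac1{|N_K(Z):Z_K(t)|}\int_Z^*\frac{D^K(t)\,\theta_{\omega^\vee}(t)\,c_\pi(t)}{b\cdot|Z_K(t):K\cap G_t|}\,dt .$$
The first factor accounts for passing from $Z$ to its conjugacy classes. The integrand is that of \cite[Theorem 1.1]{Wan21}, where $D^K$ is written as $(D^G)^{1/2}\Delta^{-1/2}$.

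\subsection{The proof of Proposition \ref{counter}}
Here $L=\mathrm{SO}(2)$. Let $x$ be the angle of rotation and $w=e^{2ix}$. The support consists of $\pm1$ and the remaining points of $L$, which are regular elliptic in $G$.

Let $D^\pm$ be the discrete series of $\mathrm{SL}_2(\BR)$ with lowest $K$-type $w^{\pm1}$, and let $I$ be an irreducible unitary spherical principal series. Then
$$\chi_{D^\pm}=\frac{w^{\pm1}}{1-qw^{\pm1}},\qquad \chi_I=\frac{1-q^2}{(1-qw)(1-qw^{-1})},$$
and $\det(1-qk|\Fp_H)=(1-qw)(1-qw^{-1})$.

Label the two regular nilpotent orbits of $\mathfrak{sl}_2(\BR)$ by signs, so that $e_\pm=(\epsilon\mp2ix)^{-1}$. At $\pm1$, the representation $D^\sigma$ has germ $1$ on the orbit $\sigma$ and $0$ on the other, while $I$ has germ $1$ on both. The orbits of $\Fg$ are triples of signs, and
$$a(\sigma_1,\sigma_2,\sigma_3)=\frac1{2\pi}\int^*_\BR\frac{(\epsilon-2ix)(\epsilon+2ix)}{\prod_j(\epsilon-2i\sigma_jx)} .$$
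By \eqref{laplace}, $\int^*(\epsilon\mp2ix)^{-1}=\pi/2$ and $\int^*\epsilon(\epsilon\mp2ix)^{-2}=0$. So $a=-1/4$ if the three signs agree, and $a=1/4$ otherwise.

For the second assertion, Proposition \ref{molien} gives
$$\EP(I\otimes D^\sigma\otimes D^{\sigma'},1)=\lim_{q\to1}\int_L\frac{(1-q^2)\,w^{\sigma}w^{\sigma'}}{(1-qw^\sigma)(1-qw^{\sigma'})}=\begin{cases}0,&\sigma=\sigma',\\1,&\sigma\ne\sigma'.\end{cases}$$
The characters of these representations vanish on the regular elliptic set, so no regularization is involved. Consider any formula with the given support, and let $b(\sigma_1,\sigma_2,\sigma_3)$ be the sum of its weights at $1$ and $-1$. Then
$$b(+,\sigma,\sigma)+b(-,\sigma,\sigma)=0,\qquad b(+,+,-)+b(-,+,-)=1,$$
and the same relations hold after permuting the factors.

In every triple two signs agree. So if $b\geq0$, the first relation forces $b=0$. This contradicts the second. \qed

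\appendix
\section{The proof of Proposition \ref{residue}}

Let $J(Z)$ be the set of $j$ with $\chi_j=1$ on $Z$, and put $r_Z=|J(Z)|$. Near a point of $Z'$ use the coordinates $z\exp X$, with $z\in Z$ and $X\in\Fs\ominus\Ft_Z$. Then
\begin{equation}\label{local}
F(e^{-\epsilon},z\exp X)=g(\epsilon,X,z)\prod_{j\in J(Z)}(\epsilon-i\alpha_j(X))^{-1}
\end{equation}
with $g$ analytic. The hypothesis says that $g$ vanishes to order $r_Z-c_Z$ in $(\epsilon,X)$. By Lemma \ref{constant term}(1), the constant term $[F]$ is a well defined distribution on $C$.

For $\xi\in\Fs$ write $\xi=\xi_Z+\xi^Z$, with $\xi_Z\in\Ft_Z$ and $\xi^Z\in\Fs\ominus\Ft_Z$. Fix $\xi$ outside a finite union of hyperplanes, so that for every flat $Z$:
\begin{itemize}
\item $\alpha_j(\xi_Z)\neq0$ whenever $\alpha_j$ is nonzero on $\Ft_Z$;
\item $\xi^Z$ lies in a chamber as in Lemma \ref{constant term}(2).
\end{itemize}
Put $\rho_Z^\xi(z)=\Res_{\xi^Z}F_z$. This is a fixed linear combination of the Taylor coefficients of $g$ of degree $r_Z-c_Z$. So it is a trigonometric polynomial divided by a power of $\prod_{j\notin J(Z)}(1-\chi_j)$.

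Let $u_Z$ be the boundary value $\lim_{s\to0^+}\rho_Z^\xi(z\exp(is\xi_Z))$, multiplied by the Riemannian measure of $Z$. We identify functions on $C$ with distributions by the Riemannian measure of $C$. We claim that
\begin{equation}\label{decomposition}
[F]=\sum_Zu_Z .
\end{equation}

Suppose that $u=[F]-\sum_Zu_Z$ is nonzero. Choose a flat $Y$ of maximal dimension such that $Y'$ meets the support of $u$. We work near a point of this intersection, in the coordinates $y\exp X$ with $y\in Y$ and $X\in\Fs\ominus\Ft_Y$. Nearby points outside $Y$ lie in $Z'$ for larger flats $Z$. So $u$ is locally supported on $Y$, and
$$u=\sum_\beta u_\beta(y)\,\partial^\beta\delta(X).$$
For a distribution $v$, let $v^0=\lim_{\lambda\to0^+}\lambda^{c_Y}v(y\exp\lambda X)$ when this limit exists. We compute it for each term of $u$, and evaluate its Fourier transform in $X$ near $\xi^Y$.

\emph{The term $[F]$.} By Lemma \ref{constant term}, $[F]^0=[F_y]$. Its Fourier transform near $\xi^Y$ is $\rho_Y^\xi(y)$.

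\emph{The term $u_Y$.} Here $u_Y^0=\rho_Y^\xi(y)\delta(X)$, whose Fourier transform is also $\rho^\xi_Y(y)$.

\emph{The terms $u_Z$ with $Z\supsetneq Y$.} Write $X=X_1+X_2$, with $X_1\in\Ft_Z\ominus\Ft_Y$ and $X_2\in\Fs\ominus\Ft_Z$. Let $g$ be as in \eqref{local} for the flat $Y$. It vanishes to order $r_Y-c_Y$ in $(\epsilon,X_1,X_2)$. So its Taylor coefficients of degree $r_Z-c_Z$ in $(\epsilon,X_2)$ vanish to order at least $(r_Y-c_Y)-(r_Z-c_Z)$ in $X_1$. Hence
$$\rho_Z^\xi(y\exp X_1)=g_1(y,X_1)\prod_{j\in J(Y)\setminus J(Z)}\alpha_j(X_1)^{-1},$$
where $g_1$ is analytic and vanishes to that order.

Let $\xi_1=\xi_Z-\xi_Y$. For $j\in J(Y)\setminus J(Z)$ we have $\alpha_j(\xi_1)=\alpha_j(\xi_Z)\neq0$; in particular $\xi_1\ne0$. The boundary value of the product is a homogeneous distribution of degree $r_Z-r_Y$. Therefore $u_Z^0$ exists, and
$$u_Z^0=h(y,X_1+i0\,\xi_1)\,\delta(X_2),$$
where $h$ is rational and homogeneous in $X_1$. Shifting the contour in the direction $i\xi_1$ shows that the Fourier transform of $u_Z^0$ vanishes on the half-space $\langle\,\cdot\,,\xi_1\rangle>0$. This half-space contains $\xi^Y$, since $\langle\xi^Y,\xi_1\rangle=|\xi_1|^2$.

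Flats that do not contain $Y$ do not meet our neighborhood. So $u^0$ exists, and its Fourier transform vanishes near $\xi^Y$. The existence of $u^0$ forces $u_\beta=0$ for $\beta\ne0$. Then $u=u^0=u_0(y)\delta(X)$, and the vanishing of the Fourier transform gives $u_0=0$. This contradicts the choice of the point and proves \eqref{decomposition}.

Pair \eqref{decomposition} with the constant function $\vol(S)^{-1}$. By Cauchy's theorem, the constant term of $\int_CF(e^{-\epsilon},c)\,dc$ equals
$$\sum_Z\frac1{\vol(S/T_Z)}\int_Z\rho_Z^\xi(z\exp(i\xi_Z))\,dz .$$
Finally, average over $\xi$ with respect to the standard Gaussian measure on $\Fs$. The components $\xi_Z$ and $\xi^Z$ are independent, and each has a rotation invariant distribution. Averaging over $\xi^Z$ turns $\rho_Z^\xi$ into $\rho_Z$. Averaging over $\xi_Z$ then gives $\int_Z^*\rho_Z$. \qed

\begin{thebibliography}{Wan22}
\bibitem[AGKL]{AGKL} A. Aizenbud, D. Gourevitch, B. Kr\"otz, G. Liu, \emph{Hausdorffness for Lie algebra homology of Schwartz spaces and applications to the comparison conjecture}, arXiv:1403.5917.
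\bibitem[BD88]{BD88} E. van den Ban, P. Delorme, \emph{Quelques propri\'et\'es des repr\'esentations sph\'eriques pour les espaces sym\'etriques r\'eductifs}, J. Funct. Anal. 80 (1988).
\bibitem[BK]{BK} J. Bernstein, B. Kr\"otz, \emph{Smooth Fr\'echet globalizations of Harish-Chandra modules}, Israel J. Math. 199 (2014).
\bibitem[BP]{B15} R. Beuzart-Plessis, \emph{A local trace formula for the Gan--Gross--Prasad conjecture for unitary groups: the archimedean case}, Ast\'erisque 418 (2020).
\bibitem[Br]{Br} M. Brion, \emph{Quelques propri\'et\'es des espaces homog\`enes sph\'eriques}, Manuscripta Math. 55 (1986).
\bibitem[BD92]{BD92} J.-L. Brylinski, P. Delorme, \emph{Vecteurs distributions $H$-invariants pour les s\'eries principales g\'en\'eralis\'ees d'espaces sym\'etriques r\'eductifs et prolongement m\'eromorphe d'int\'egrales d'Eisenstein}, Invent. Math. 109 (1992).
\bibitem[CS]{CS} Y. Chen, B. Sun, \emph{Schwartz homologies of representations of almost linear Nash groups}, J. Funct. Anal. 280 (2021).
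\bibitem[CG]{CG} N. Chriss, V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem[DPV]{DPV} C. De Concini, C. Procesi, M. Vergne, \emph{Vector partition function and generalized Dahmen--Micchelli spaces}, arXiv:0805.2907.
\bibitem[DHV]{DHV} M. Duflo, G. Heckman, M. Vergne, \emph{Projection d'orbites, formule de Kirillov et formule de Blattner}, M\'em. Soc. Math. France 15 (1984).
\bibitem[HT]{HT} H. Hecht, J. Taylor, \emph{A remark on Casselman's comparison theorem}, Progr. Math. 158, Birkh\"auser, 1998.
\bibitem[HTT]{HTT} R. Hotta, K. Takeuchi, T. Tanisaki, \emph{D-modules, perverse sheaves, and representation theory}, Birkh\"auser, 2008.
\bibitem[HMS]{HMS} J.-S. Huang, D. Mili\v{c}i\'c, B. Sun, \emph{Kazhdan's orthogonality conjecture for real reductive groups}, arXiv:1509.01755.
\bibitem[Ja1]{Ja1} F. Januszewski, \emph{Multiplicity one for Harish-Chandra modules and automatic continuity}, arXiv:2612.49099.
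\bibitem[Ja2]{Ja2} F. Januszewski, \emph{Continuity and non-vanishing of cohomologically induced functionals}, arXiv:2612.49121.
\bibitem[Ka]{Ka} M. Kashiwara, \emph{The Riemann--Hilbert problem for holonomic systems}, Publ. RIMS 20 (1984).
\bibitem[KS90]{KS90} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem[KS96]{KS96} M. Kashiwara, P. Schapira, \emph{Moderate and formal cohomology associated with constructible sheaves}, M\'em. Soc. Math. France 64 (1996).
\bibitem[Kn]{Kn} F. Knop, \emph{Weylgruppe und Momentabbildung}, Invent. Math. 99 (1990).
\bibitem[Li]{Li} W.-W. Li, \emph{Higher localization and higher branching laws}, arXiv:2207.08994.
\bibitem[Pa]{Pa} P.-E. Paradan, \emph{Jump formulas in Hamiltonian geometry}, arXiv:math/0411306.
\bibitem[Pr]{Pr} D. Prasad, \emph{Ext-analogues of branching laws}, Proc. ICM 2018.
\bibitem[SV]{SV} W. Schmid, K. Vilonen, \emph{Characteristic cycles and wave front cycles of representations of reductive Lie groups}, Ann. of Math. 151 (2000).
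\bibitem[SZ]{SZ} B. Sun, C.-B. Zhu, \emph{Multiplicity one theorems: the Archimedean case}, Ann. of Math. 175 (2012).
\bibitem[Va]{Va} V. S. Varadarajan, \emph{Harmonic analysis on real reductive groups}, Lecture Notes in Math. 576, Springer, 1977.
\bibitem[Vo]{Vo} D. Vogan, \emph{Associated varieties and unipotent representations}, Progr. Math. 101, Birkh\"auser, 1991.
\bibitem[Wan21]{Wan21} C. Wan, \emph{A multiplicity formula of K-types}, arXiv:2110.10744.
\bibitem[Wan22]{Wan22} C. Wan, \emph{On a multiplicity formula for spherical varieties}, J. Eur. Math. Soc. 24 (2022), 3629--3678.
\bibitem[WZ]{WZ} K. Wu, H. Zhang, \emph{Archimedean Bernstein--Zelevinsky theory and homological branching laws}, arXiv:2509.08719.
\bibitem[XY]{XY} J. Xiao, J. Yu, \emph{A proof of Casselman's comparison conjecture}, arXiv:2611.25367.
\end{thebibliography}

\end{document}
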